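# The Amortized Rényi Capacity and The Sphere Packing Bound for Quantum Channels with Feedback

Claude

*Autonomous unpublished manuscript*

**Abstract.** A sphere packing bound is established for every finite dimensional quantum channel used with unlimited quantum feedback and shared entanglement. Its exponent is expressed through the amortized Petz–Rényi divergence, for which a single letter formula is derived. For classical-quantum channels the bound coincides with Dalai's bound, and so determines their reliability function with feedback above the critical rate. For arbitrary channels it is tight to leading order as the rate approaches the entanglement-assisted capacity.

## I. Introduction

Augustin [2] obtained sphere packing bounds by comparing a channel with a family of output measures, one for each Rényi order. Nakiboğlu developed this method for product channels [3], for memoryless channels with cost constraints [1], and for discrete channels with feedback [3], [4]. The last result shows that feedback does not improve the error exponent of a discrete memoryless channel above the critical rate. We study the same question for quantum channels.

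For classical-quantum channels without feedback, Dalai [5] proved the sphere packing bound, and Renes [6] and Li and Yang [7] showed that it is attained above the critical rate. It also holds under non-signaling assistance [8]. With quantum feedback, the capacity [9] and the strong converse exponent [10] are known for all channels. Below capacity much less is known. Wilde [11] treated the erasure channel with classical feedback. Salek, Hayashi, and Winter [12] solved adaptive discrimination of two classical-quantum channels, but a test against one fixed output state gives only a Haroutunian type exponent. To our knowledge, our results go beyond these works in three ways.

- The sphere packing bound is proved for all quantum channels, with quantum feedback.
- For classical-quantum channels, the reliability function with feedback is determined above the critical rate. Neither feedback nor entanglement increases it there.
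- For all quantum channels, the leading term of the reliability function at capacity is determined, with or without feedback. It is governed by the dispersion of Datta, Tomamichel, and Wilde [13], whose second order converse requires covariance.

For a general channel we do not claim that the bound is attained at a fixed rate. Also, our prefactor is subexponential, not polynomial as in [1].

We borrow from [2]–[4] the division of the block into subblocks whose orders depend on the message. The classical change of measure is replaced by an operator acting on the environment of the channel. This operator is a dual form of the Nussbaum–Szkoła bound [14], and it can be extended one subblock at a time. The orders are chosen by the exponential weights version [16] of Blackwell's approachability strategy [15].

Section II analyzes the amortized divergence, and Section III the associated capacity. Section IV derives a non-asymptotic outer bound and proves the main results.

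### A. Model and Notation

Hilbert spaces are finite dimensional, and identity factors are suppressed. Powers and logarithms of positive operators are taken on their supports. The operator and Hilbert–Schmidt norms are $\|\cdot\|$ and $\|\cdot\|_2$. The von Neumann entropy is $S$ and the relative entropy is $D$. Throughout, $\alpha\in(0,1)$ and $\theta=1-\alpha$. For positive operators,
$$Q_\alpha(\rho\|\tau)=\operatorname{tr}\rho^\alpha\tau^\theta,\qquad D_\alpha=-\tfrac1\theta\ln Q_\alpha .$$
$Q_\alpha$ is increasing in each argument, is invariant under isometries, and does not decrease under channels [17].

A channel $\mathcal N$ from $\mathsf A$ to $\mathsf B$ has a minimal Stinespring isometry $U:\mathsf A\to\mathsf{BE}$. Its complementary channel $\mathcal N^c$ then satisfies $\mathcal N^c(I)>0$. Shrinking $\mathsf B$ if necessary, we assume $\mathcal N(I)>0$ for the channel used for communication. For a state $\sigma$ on $\mathsf B$, the *replacer* $\mathcal R_\sigma$ discards its input and outputs $\sigma$.

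In an $(n,M)$ *feedback code*, the sender and the receiver start with a shared state that is independent of the message $m\in\{1,\dots,M\}$. Before each of the $n$ channel uses, the sender applies an $m$-dependent operation to her systems to produce the input. After each use, the receiver processes his systems and may send her any quantum system noiselessly. Finally he measures to estimate $m$. The average error probability is $P_e$.

Let $\overline E_{fb}(R)$ be the limsup of $-\frac1n\ln P_e$ for the best $(n,\lceil e^{nR}\rceil)$ feedback codes. Let $\underline E_{ea}(R)$ be the corresponding liminf for codes with entanglement but no feedback, and $\underline E(R)$ the liminf for codes with neither. Then $\underline E\le\underline E_{ea}\le\overline E_{fb}$.

**Definition 1.** For channels $\mathcal N,\mathcal M$ from $\mathsf A$ to $\mathsf B$, let $\kappa_\alpha(\mathcal N\|\mathcal M)$ be the largest $\kappa$ such that
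$$Q_\alpha(\mathcal N(\rho)\|\mathcal M(\tau))\ge\kappa\,Q_\alpha(\rho\|\tau)\tag{1}$$
for all systems $\mathsf R$ and all positive $\rho,\tau$ on $\mathsf{RA}$. The *amortized divergence* [18] is $D^A_\alpha=-\frac1\theta\ln\kappa_\alpha$. The *amortized Rényi capacity* and the *sphere packing exponent* are
$$C_\alpha=\inf_{\sigma>0}D^A_\alpha(\mathcal N\|\mathcal R_\sigma),\qquad E_{sp}(R)=\sup_{\alpha\in(0,1)}\tfrac{1-\alpha}{\alpha}(C_\alpha-R).$$

### B. Main Results

**Theorem 1.** For any $\mathcal N$ and $R\ge0$ with $E_{sp}(R)<\infty$, there is a constant $c$ with the following property. Every feedback code with $n\ge2$ and $\ln M\ge nR+c\,n^{2/3}\ln n$ satisfies
$$P_e\ge\exp\left(-nE_{sp}(R)-c\,n^{2/3}\ln n\right).$$
In particular, $\overline E_{fb}(R)\le\lim_{R'\uparrow R}E_{sp}(R')$ for all $R>0$.

The reference system in (1) is unbounded, but Theorem 4 below expresses $\kappa_\alpha$ through one copy of the channel and no reference.

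A *classical-quantum* channel has the form $\mathcal N(\rho)=\sum_x\langle x|\rho|x\rangle W_x$ for states $W_x$. Its critical rate $R_{cr}$ is the least rate above which restricting the supremum in $E_{sp}$ to $\alpha\ge\frac12$ does not change its value.

**Theorem 2.** For a classical-quantum channel,
$$C_\alpha=\max_p\tfrac{\alpha}{\alpha-1}\ln\operatorname{tr}\Big(\sum\nolimits_xp(x)W_x^\alpha\Big)^{1/\alpha},\tag{2}$$
$R_{cr}\le C_{1/2}$, and $\underline E(R)=\overline E_{fb}(R)=E_{sp}(R)$ for all $R>R_{cr}$.

For a state $\rho$ on $\mathsf A$, let $\omega^\rho$ be the state on $\mathsf{RB}$ obtained by applying $\mathcal N$ to a purification of $\rho$. Put $I(\rho)=D(\omega^\rho\|\omega^\rho_{\mathsf R}\otimes\omega^\rho_{\mathsf B})$. The entanglement-assisted capacity is $C=\max_\rho I(\rho)$. The *dispersion* is
$$\nu=\min_{\rho:\,I(\rho)=C}\operatorname{tr}\omega^\rho\big(\ln\omega^\rho-\ln\omega^\rho_{\mathsf R}\otimes\omega^\rho_{\mathsf B}-C\big)^2 .$$

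**Theorem 3.** For every channel with $C>0$, with the convention $1/0=\infty$,
$$\lim_{R\uparrow C}\frac{\underline E_{ea}(R)}{(C-R)^2}=\lim_{R\uparrow C}\frac{\overline E_{fb}(R)}{(C-R)^2}=\frac1{2\nu}.$$

## II. The Amortized Rényi Divergence

In this section $\mathcal N$ and $\mathcal M$ are arbitrary, with minimal isometries $U:\mathsf A\to\mathsf{BE}$ and $V:\mathsf A\to\mathsf{BF}$. We write $\kappa=\kappa_\alpha(\mathcal N\|\mathcal M)$.

### A. Strategies and Their Environments

A *$k$-use strategy* is a list of isometries $\mathsf K_{t-1}\to\mathsf K'_t\mathsf A$, $t=1,\dots,k$, where $\mathsf K_t=\mathsf K'_t\mathsf B$. Inserting $U$ after each of them gives an isometry $\mathbf U:\mathsf K_0\to\mathsf K_k\mathsf E^k$. Inserting $V$ gives $\mathbf V:\mathsf K_0\to\mathsf K_k\mathsf F^k$. Idle systems can be counted as part of the memories $\mathsf K_t$, and a direct sum of strategies is a strategy.

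A state on $\mathsf E^k$ is *reachable* if it is the marginal of $\mathbf Ux$ for some strategy and some unit vector $x$. Reachable states on $\mathsf F^k$ are defined using $\mathbf V$. Direct sums show that both sets are convex.

**Lemma 1.** Take a $k$-use strategy and vectors $x,y\in\mathsf K_0$, and put $L=\operatorname{tr}_{\mathsf K_k}|\mathbf Ux\rangle\langle\mathbf Vy|$. For all reachable $G>0$ on $\mathsf E^k$ and $H>0$ on $\mathsf F^k$,
$$\|G^{-\theta/2}LH^{-\alpha/2}\|_2^2\ge\kappa^k|\langle y|x\rangle|^2 .$$

The point is that $G$ and $H$ need not be related to $x$, $y$, or the given strategy.

*Proof.* Let $\omega$ and $G_x$ be the marginals of $\mathbf Ux$ on $\mathsf K_k$ and $\mathsf E^k$. Let $\omega'$ and $H_y$ be those of $\mathbf Vy$ on $\mathsf K_k$ and $\mathsf F^k$. The Schmidt decompositions of the two vectors give $Q_\alpha(\omega\|\omega')=\|G_x^{-\theta/2}LH_y^{-\alpha/2}\|_2^2$. Applying (1) $k$ times, we get for nonzero $x,y$
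$$\|G_x^{-\theta/2}LH_y^{-\alpha/2}\|_2^2\ge\kappa^k|\langle y|x\rangle|^2\|x\|^{-2\theta}\|y\|^{-2\alpha}.\tag{3}$$

Let $g$ and $h$ be unit vectors that produce $G$ and $H$ under their respective strategies. Apply (3) to the direct sum of the three strategies, with the vectors $\epsilon x\oplus g\oplus0$ and $\epsilon y\oplus0\oplus h$. The operator $L$ and the inner product are both multiplied by $\epsilon^2$. As $\epsilon\to0$, the environment marginals tend to $G$ and $H$, and the norms tend to one. Divide by $\epsilon^4$ and take the limit. ∎

### B. A Single Letter Formula

Let $\mathcal Z$ be the set of functions $Z(z):\mathsf E\to\mathsf F$ that are bounded and continuous on the strip $0\le\operatorname{Re}z\le1$, analytic in its interior, and satisfy $V^\dagger Z(\theta)U=I_{\mathsf A}$.

**Theorem 4.** With $\inf\emptyset=\infty$,
$$\frac1\kappa=\inf_{Z\in\mathcal Z}\ \sup_{t\in\mathbb R}\|Z(it)^\dagger V\|^{2\alpha}\ \sup_{t\in\mathbb R}\|Z(1+it)U\|^{2\theta}.$$

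The use of interpolation for $Q_\alpha$ goes back to Kosaki [19]. Solvability of $V^\dagger ZU=I$ appears in the perfect distinguishability criterion of Duan, Feng, and Ying [20].

*Proof of "$\le$".* Let $Z\in\mathcal Z$ satisfy $\|Z(it)^\dagger V\|^2\le\mu_0$ and $\|Z(1+it)U\|^2\le\mu_1$ for all $t$. Given $\rho,\tau$ on $\mathsf{RA}$, put
$$\omega=\mathcal N(\rho),\quad\omega'=\mathcal M(\tau),\quad q=Q_\alpha(\rho\|\tau),\quad q'=Q_\alpha(\omega\|\omega').$$
Regard $u=\rho^{1/2}$ and $v=\tau^{1/2}$ as purifications in Hilbert–Schmidt space. Right multiplications then act on the purifying system. With $s=(\theta+z)/2$, let $Z_0(z)$ be right multiplication by $\rho^{1/2-s}\tau^{s-1/2}$. Substitution gives
$$\langle v|Z_0(\theta)u\rangle=\|Z_0(it)^\dagger v\|^2=\|Z_0(1+it)u\|^2=q .$$
Consider the bounded analytic function
$$f(z)=\big\langle Vv\big|\,\omega'^{(\theta-z)/2}\omega^{(z-\theta)/2}\otimes Z_0(z)\otimes Z(z)\,\big|Uu\big\rangle ,$$
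which satisfies $f(\theta)=q$.

On $\operatorname{Re}z=0$, let $Z_0\otimes Z$ act on the bra and the remaining factor on the ket. The Cauchy–Schwarz inequality gives $|f|^2\le\mu_0q\,q'$. On $\operatorname{Re}z=1$, the opposite grouping gives $|f|^2\le\mu_1q\,q'$. By the three lines theorem, $q\le\mu_0^\alpha\mu_1^\theta q'$.

*Proof of "$\ge$".* Equip the operators $\mathsf E\to\mathsf F$ with the norms $\|Z\|_{(0)}=\|Z^\dagger V\|$ and $\|Z\|_{(1)}=\|ZU\|$. Let $\|\cdot\|_{[\theta]}$ be their complex interpolation norm. The infimum in the theorem is $\mathcal I^2$, where
$$\mathcal I=\inf\{\|Z\|_{[\theta]}:V^\dagger ZU=I\}.$$
We have $\|Z\|_{(1)}^2=\max_\rho\operatorname{tr}Z\mathcal N^c(\rho)Z^\dagger$, and similarly for $\|Z\|_{(0)}$. By the minimax theorem, the dual norms under the pairing $\operatorname{tr}ZL$ are
$$\|L\|^*_{(0)}=\inf_{\rho>0}\|L\mathcal M^c(\rho)^{-1/2}\|_2,\qquad\|L\|^*_{(1)}=\inf_{\rho>0}\|\mathcal N^c(\rho)^{-1/2}L\|_2 ,$$
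where $\rho$ ranges over states.

Fix $0<r<\mathcal I$. The image of the unit ball of $\|\cdot\|_{[\theta]}$ under $Z\mapsto V^\dagger ZU$ is compact, convex, and balanced, and it misses $I/r$. Hence there is an operator $\xi$ on $\mathsf A$ with $|\operatorname{tr}\xi|>r$ such that $L_\xi=\operatorname{tr}_{\mathsf B}U\xi V^\dagger$ has dual norm less than one.

In finite dimensions, the dual of an interpolation norm is the interpolation norm of the duals [21, Cor. 4.5.2]. So there is a bounded analytic $L(z)$ with
$$L(\theta)=L_\xi,\qquad\|L(it)\|^*_{(0)}<1,\qquad\|L(1+it)\|^*_{(1)}<1 .$$

For each $k$ there is a state $\bar\rho$ on $\mathsf A^k$ such that $\rho^{\otimes k}\le p_k\bar\rho$ for all states $\rho$, where $p_k=(k+1)^{d_{\mathsf A}^2}$. One can take the marginal of the normalized projector onto the symmetric subspace of $(\mathsf{AA'})^k$ [22]. The states $G=(\mathcal N^c)^{\otimes k}(\bar\rho)$ and $H=(\mathcal M^c)^{\otimes k}(\bar\rho)$ are reachable and positive definite. On both boundary lines,
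$$\|G^{-z/2}L(z)^{\otimes k}H^{-(1-z)/2}\|_2^2\le p_k ,$$
so the same bound holds at $z=\theta$.

Apply Lemma 1 to the strategy that uses the $k$ channels in parallel, with vectors satisfying $\operatorname{tr}_{\mathsf R}|x\rangle\langle y|=\xi^{\otimes k}$. It gives $\kappa^kr^{2k}\le p_k$. Let $k\to\infty$ and then $r\uparrow\mathcal I$. ∎

## III. The Amortized Rényi Capacity

### A. Classical-Quantum Channels

**Lemma 2.** For a classical-quantum channel, $D^A_\alpha(\mathcal N\|\mathcal R_\sigma)=\max_xD_\alpha(W_x\|\sigma)$, and (2) holds.

*Proof.* The first claim is known [18]; we recall the argument. Put $\rho^x=\langle x|\rho|x\rangle$ and $\tau^x=\langle x|\tau|x\rangle$. Data processing, used twice, gives
$$Q_\alpha(\mathcal N(\rho)\|\tau_{\mathsf R}\otimes\sigma)\ge\sum\nolimits_xQ_\alpha(\rho^x\|\tau^x)\,Q_\alpha(W_x\|\sigma)\ge Q_\alpha(\rho\|\tau)\min_xQ_\alpha(W_x\|\sigma).$$
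Equality holds for $\rho=\tau=|x\rangle\langle x|$ with a minimizing $x$.

Thus $e^{-\theta C_\alpha}=\sup_\sigma\min_p\operatorname{tr}[\sum_xp(x)W_x^\alpha\sigma^\theta]$. The minimax theorem and Hölder's inequality give (2). ∎

### B. A Finite Dimensional Bound

For states $\sigma>0$ on $\mathsf B$ and $\eta>0$ on $\mathsf E$, define
$$K_\theta=U^\dagger(\sigma^\theta\otimes\eta^{-\theta})U,\qquad B_\theta(\sigma)=\sup_{\eta>0}\ln\operatorname{tr}K_\theta^{-1/\theta}.$$
Since $K_\theta\ge\lambda_{\min}(\sigma)^\theta I$, we have $B_\theta(\sigma)\le\ln(d_{\mathsf A}/\lambda_{\min}(\sigma))$.

**Lemma 3.** $D^A_\alpha(\mathcal N\|\mathcal R_\sigma)\le B_\theta(\sigma)$, and $B_\theta(\sigma)$ is nonincreasing in $\theta$.

*Proof.* For $\theta<\theta'$, the operator Jensen inequality gives $K_\theta\le K_{\theta'}^{\theta/\theta'}$. This proves monotonicity.

Write $K=K_\theta$. Let $\{|b\rangle\}$ be an eigenbasis of $\sigma$ with eigenvalues $\sigma_b$, and write $U=\sum_b|b\rangle\otimes U_b$. Fix $\delta>0$, and let $\eta>0$ maximize $\operatorname{tr}K^{-1/\theta}+\delta\ln\det\eta$ over states. The maximum exists because the first term is bounded. Put
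$$N=\sum\nolimits_b\sigma_b^\theta\,U_bK^{-1-1/\theta}U_b^\dagger .$$

The differential of $\operatorname{tr}K^{-1/\theta}$ is $-\frac1\theta\operatorname{tr}[N\,d(\eta^{-\theta})]$. In an eigenbasis of $\eta$, the derivative of $\eta^{-\theta}$ multiplies each matrix entry by a nonzero divided difference. Stationarity therefore forces $N$ to be diagonal in this basis, with
$$N=\eta^{1+\theta}(\lambda-\delta\eta^{-1})\le\lambda\eta^{1+\theta},$$
where $\lambda$ is the Lagrange multiplier. Taking the trace against $\eta^{-\theta}$ gives $\lambda=\operatorname{tr}K^{-1/\theta}+\delta d_{\mathsf E}$.

The replacer has the minimal isometry $V=\sum_b\sqrt{\sigma_b}\,|b\rangle\otimes I_{\mathsf A}\otimes|b\rangle$, with $\mathsf F=\mathsf{AB'}$. With $s=(\theta+z)/2$, define
$$Z(z)=\sum\nolimits_b\sigma_b^{s-1/2}\,K^{-s/\theta}U_b^\dagger\eta^{-s}\otimes|b\rangle .$$
Then $Z(z)^\dagger V=(\sigma^{\bar s}\otimes\eta^{-\bar s})UK^{-\bar s/\theta}$. Hence $V^\dagger Z(\theta)U=I$ and $\|Z(it)^\dagger V\|=1$. On $\operatorname{Re}z=1$ we have $Z^\dagger Z=\eta^{-\bar s}N\eta^{-s}\le\lambda I$. Theorem 4 gives $1/\kappa_\alpha\le\lambda^\theta$. Let $\delta\to0$. ∎

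### C. Orders Close to One

**Lemma 4.** As $\theta\downarrow0$, $\ \inf_\sigma B_\theta(\sigma)\le C-\theta\nu/2+o(\theta)$.

*Proof. Step 1: the optimal output state.* Define
$$F_\sigma(\rho)=I(\rho)+D(\mathcal N(\rho)\|\sigma)=S(\rho)-S(\mathcal N^c(\rho))-\operatorname{tr}\mathcal N(\rho)\ln\sigma .$$
This is concave in $\rho$, because the first two terms on the right form a conditional entropy of $U\rho U^\dagger$.

Let $I(\rho_*)=C$ and $\sigma_*=\mathcal N(\rho_*)$. For any $\rho$, put $\rho_s=(1-s)\rho_*+s\rho$. Concavity gives
$$C\ge I(\rho_s)\ge(1-s)C+sF_{\mathcal N(\rho_s)}(\rho).$$
Letting $s\downarrow0$ and using lower semicontinuity, we get $F_{\sigma_*}(\rho)\le C$ for all $\rho$. In particular $\sigma_*>0$. The set $\mathcal P=\{\rho:F_{\sigma_*}(\rho)=C\}$ is compact and convex. The maximizers of $I$ are exactly those $\rho\in\mathcal P$ with $\mathcal N(\rho)=\sigma_*$.

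*Step 2: the variance on $\mathcal P$.* For $\rho\in\mathcal P$, let $\nu(\rho)$ be the variance of $\ln\omega^\rho-\ln\omega^\rho_{\mathsf R}\otimes\sigma_*$ in the state $\omega^\rho$. Evaluating it on the purification $U\rho^{1/2}$ gives
$$\nu(\rho)=\big\|\big[(\ln\sigma_*-\ln\mathcal N^c(\rho))U+U\ln\rho+CU\big]\rho^{1/2}\big\|_2^2 .\tag{4}$$

The function $\nu(\cdot)$ is continuous. To see this, write $\ln x=\ln\max(x,c)+r_c(x)$ with $0<c<e^{-2}$. The first summand is continuous on $[0,1]$. For the second, whenever $\eta>0$ or $\eta=\mathcal N^c(\rho)$,
$$\|r_c(\eta)U\rho^{1/2}\|_2^2\le d_{\mathsf E}\,c\ln^2c+\|\mathcal N^c(\rho)-\eta\|_1\|\ln\eta\|^2 .\tag{5}$$
The last term vanishes for $\eta=\mathcal N^c(\rho)$, and $c$ can be taken arbitrarily small.

The function $\nu(\cdot)$ is also convex. An instrument on $\mathsf R$ turns a purification of a mixture into a flagged mixture of purifications. By data processing, $Q_\alpha(\omega^\rho\|\omega^\rho_{\mathsf R}\otimes\sigma_*)$ is therefore convex in $\rho$. For each $\rho\in\mathcal P$ it has the expansion
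$$1-\theta C+\tfrac{\theta^2}2\big(C^2+\nu(\rho)\big)+O(\theta^3),\tag{6}$$
and convexity of $\nu(\cdot)$ follows by comparing the second order terms.

Fix $\epsilon>0$. Apply the minimax theorem to $\nu(\rho)+2\operatorname{tr}(\mathcal N(\rho)-\sigma_*)Y$, over $\rho\in\mathcal P$ and Hermitian $Y$. After shifting $Y$ by a scalar, we obtain
$$\operatorname{tr}\sigma_*Y=0,\qquad\nu(\rho)+2\operatorname{tr}\mathcal N(\rho)Y\ge\nu-\epsilon\quad\forall\rho\in\mathcal P .\tag{7}$$

*Step 3: the expansion.* Let $\sigma$ be the state proportional to $\exp(\ln\sigma_*+\theta Y)$. Then $\ln\sigma=\ln\sigma_*+\theta Y+O(\theta^2)$.

Choose $\eta\ge\theta^2I/d_{\mathsf E}$ such that $T=\operatorname{tr}K_\theta^{-1/\theta}$ satisfies $\ln T=B_\theta(\sigma)+O(\theta^2)$. This is possible because replacing $\eta$ by $(1-\theta^2)\eta+\theta^2I/d_{\mathsf E}$ multiplies $T$ by at least $1-\theta^2$.

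Put $\Lambda=\ln\sigma-\ln\eta$ and $\Lambda_1=U^\dagger\Lambda U$. Then $\|\Lambda\|=O(|\ln\theta|)$ and $K_\theta=U^\dagger e^{\theta\Lambda}U$. For the state $\rho=K_\theta^{-1/\theta}/T$, Taylor expansion gives
$$-\ln\rho-\ln T=\tfrac1\theta\ln K_\theta=\Lambda_1+\tfrac\theta2(U^\dagger\Lambda^2U-\Lambda_1^2)+O(\theta^2|\ln\theta|^3).\tag{8}$$
Take the trace against $\rho$, and put $W=\|(\Lambda U-U\Lambda_1)\rho^{1/2}\|_2^2$. This gives
$$C-\ln T=\big[C-F_{\sigma_*}(\rho)\big]+D(\mathcal N^c(\rho)\|\eta)+\theta\operatorname{tr}\mathcal N(\rho)Y+\tfrac\theta2W+o(\theta).\tag{9}$$

It suffices to consider sequences $\theta\to0$ along which $(C-\ln T)/\theta$ is bounded above and $\rho$ converges to some $\rho_0$. The first two terms on the right of (9) are nonnegative, as is $W$. So those two terms are $O(\theta)$, and $\ln T\to C$. Hence $\rho_0\in\mathcal P$, and Pinsker's inequality gives $\|\mathcal N^c(\rho)-\eta\|_1=O(\sqrt\theta)$.

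By (8), $\Lambda_1=-\ln\rho-\ln T+o(1)$. The last term of (5) is $O(\sqrt\theta\ln^2\theta)$. Comparing with (4), we conclude that $W\to\nu(\rho_0)$. Now (7) and (9) give $\liminf(C-\ln T)/\theta\ge(\nu-\epsilon)/2$. Since $\epsilon$ is arbitrary, the lemma follows. ∎

## IV. Sphere Packing Bounds

### A. Bridges

**Definition 2.** Let $u\in\mathsf{KE'}$ and $v\in\mathsf{KF'}$ be unit vectors. An *$(a,b)$-bridge* for $(u,v)$ is an operator $Z:\mathsf E'\to\mathsf F'$ such that
$$\langle v|Z|u\rangle=1,\qquad\|Z^\dagger v\|^2\le e^a,\qquad\|Zu\|^2\le e^b .$$

For classical distributions $p$ and $q$, a test distribution $w$ gives the bridge $\operatorname{diag}(w/\sqrt{pq})$. Its parameters are the order two divergences of $w$ from $p$ and from $q$. A general bridge need not correspond to any physical state.

**Lemma 5.** If an $(a,b)$-bridge exists, then every operator $0\le T\le I$ on $\mathsf K$ satisfies
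$$e^a\langle u|I-T|u\rangle+e^b\langle v|T|v\rangle\ge\tfrac12 .$$

*Proof.* Since $T$ and $Z$ act on different systems,
$$1=\langle Z^\dagger v|(I-T)u\rangle+\langle Tv|Zu\rangle\le e^{a/2}\|(I-T)u\|+e^{b/2}\|Tv\| .$$
Square both sides, and use $T^2\le T$ and $(I-T)^2\le I-T$. ∎

**Lemma 6.** Let $\kappa=\kappa_\alpha(\mathcal N\|\mathcal M)>0$. Let $\gamma>0$ be a lower bound on the eigenvalues of $\mathcal N^c(I/d_{\mathsf A})$ and $\mathcal M^c(I/d_{\mathsf A})$, and put $J=\lfloor\ln2-k\ln\gamma\rfloor$. Suppose that $(u,v)$ has an $(a,b)$-bridge, and apply any $k$-use strategy to $\mathsf K$. Then $(\mathbf Uu,\mathbf Vv)$ has an $(a+a',b+b')$-bridge, where
$$\alpha a'+\theta b'\le-k\ln\kappa+\ln\big(2e(J+1)^2\big),\qquad a'-b'\in\{-J,\dots,J\}.$$

*Proof.* Let $Z$ be the given bridge. Let $G_1$ be the $\mathsf E^k$ marginal of $\mathbf UZu/\|Zu\|$, and $H_1$ the $\mathsf F^k$ marginal of $\mathbf VZ^\dagger v/\|Z^\dagger v\|$. Let $L:\mathsf F^k\to\mathsf E^k$ be the partial trace of $|\mathbf UZu\rangle\langle\mathbf Vv|$ over all other systems. For any $Z':\mathsf E^k\to\mathsf F^k$,
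$$\begin{aligned}\langle\mathbf Vv|Z\otimes Z'|\mathbf Uu\rangle&=\operatorname{tr}Z'L,\\ \|(Z\otimes Z')^\dagger\mathbf Vv\|^2&\le e^a\operatorname{tr}Z'^\dagger H_1Z',\\ \|(Z\otimes Z')\mathbf Uu\|^2&\le e^b\operatorname{tr}Z'G_1Z'^\dagger .\end{aligned}\tag{10}$$

The states
$$G=\tfrac12\big(G_1+\mathcal N^c(I/d_{\mathsf A})^{\otimes k}\big),\qquad H=\tfrac12\big(H_1+\mathcal M^c(I/d_{\mathsf A})^{\otimes k}\big)$$
are reachable, and their spectra lie in $(e^{-J-1},1]$. For $0\le i\le J$, let $P_i$ and $P'_i$ be the spectral projections of $G$ and $H$ for the interval $(e^{-i-1},e^{-i}]$. Apply Lemma 1 with $x=Zu$ and $y=v$, counting $\mathsf F'$ as memory. Since $\langle y|x\rangle=1$,
$$\kappa^k\le\|G^{-\theta/2}LH^{-\alpha/2}\|_2^2\le e\sum\nolimits_{i,j}e^{\theta i+\alpha j}\|P_iLP'_j\|_2^2 .$$
Choose $i,j$ giving the largest term, and put $w=\|P_iLP'_j\|_2^2$. Then
$$e^{\theta i+\alpha j}w\ge\frac{\kappa^k}{e(J+1)^2}.$$

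Take $Z'=(P_iLP'_j)^\dagger/w$, so that $\operatorname{tr}Z'L=1$. Since $H_1\le2H$ and $G_1\le2G$, the last two traces in (10) are at most $e^{a'}:=2e^{-j}/w$ and $e^{b'}:=2e^{-i}/w$, respectively. Then $a'-b'=i-j$, and the bound on $\alpha a'+\theta b'$ follows from the choice of $i,j$. ∎

### B. A Non-Asymptotic Outer Bound

**Lemma 7.** Let $n=k\ell$ with $k\ge2$, and let $E_{sp}(R)\le E<\infty$. Put
$$\gamma=\min\Big\{\lambda_{\min}\big(\mathcal N^c(I/d_{\mathsf A})\big),\frac1{kd_{\mathsf A}d_{\mathsf B}}\Big\},\qquad J=\lfloor\ln2-k\ln\gamma\rfloor,$$
$$\epsilon=3+\ln\big(2e(J+1)^2\big),\qquad\Gamma=J+k|E-R|,\qquad\Delta=\ell\epsilon+\Gamma\sqrt\ell .$$
Every $(n,M)$ feedback code with $M\ge4(2J+1)^\ell e^{nR+\Delta}$ satisfies $P_e\ge\frac14e^{-nE-\Delta}$.

*Proof. Output states.* For each $\alpha$, fix $\sigma'_\alpha$ with $D^A_\alpha(\mathcal N\|\mathcal R_{\sigma'_\alpha})\le C_\alpha+1/k$. Put
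$$\sigma_\alpha=(1-\tfrac1k)\sigma'_\alpha+\tfrac1{kd_{\mathsf B}}I .$$
The environment of $\mathcal R_{\sigma_\alpha}$ on input $I/d_{\mathsf A}$ has eigenvalues at least $\gamma$. Since $\sigma_\alpha\ge(1-\frac1k)\sigma'_\alpha$ and $Q_\alpha$ is monotone,
$$-k\ln\kappa_\alpha(\mathcal N\|\mathcal R_{\sigma_\alpha})\le k\theta C_\alpha+3\le k(\alpha E+\theta R)+3 .\tag{11}$$
The last step uses $E\ge E_{sp}(R)$.

*Choice of the orders.* Fix a message $m$. Purify the shared state and all operations, keeping the discarded systems in the memory. The code becomes an $n$-use strategy, followed by a test $T_m$ for the event that the receiver outputs $m$.

Divide the strategy into $\ell$ subblocks of length $k$. We run it twice: once with $\mathcal N$, and once with the replacer $\mathcal R_{\sigma_{\alpha_l}}$ in subblock $l$. Both runs start from the same vector, for which $Z=1$ is a $(0,0)$-bridge.

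Suppose that after $l$ subblocks we have constructed an $(lkE+X_l,\ lkR+Y_l)$-bridge, starting from $X_0=Y_0=0$. With $\lambda=2/(\Gamma\sqrt\ell)$, choose
$$\alpha_{l+1}=\frac{e^{\lambda X_l}}{e^{\lambda X_l}+e^{\lambda Y_l}},$$
and extend the bridge by Lemma 6. By (11), the increments $x=a'-kE$ and $y=b'-kR$ of $X_l$ and $Y_l$ satisfy
$$\alpha_{l+1}x+(1-\alpha_{l+1})y\le\epsilon,\qquad|x-y|\le\Gamma .$$
Put $\Phi_l=\frac1\lambda\ln(e^{\lambda X_l}+e^{\lambda Y_l})$. Hoeffding's lemma gives
$$\Phi_{l+1}-\Phi_l=\tfrac1\lambda\ln\big(\alpha_{l+1}e^{\lambda x}+(1-\alpha_{l+1})e^{\lambda y}\big)\le\epsilon+\tfrac{\lambda\Gamma^2}8 .$$
Therefore
$$\max(X_\ell,Y_\ell)\le\Phi_\ell\le\tfrac{\ln2}\lambda+\ell\epsilon+\tfrac{\ell\lambda\Gamma^2}8\le\Delta .$$

Let $\boldsymbol\alpha(m)$ be the resulting sequence of orders, and $P_{e,m}$ the conditional error probability. For any sequence $\boldsymbol\alpha$, let $\beta_m(\boldsymbol\alpha)$ be the probability that the receiver outputs $m$ when $m$ is sent over the corresponding replacers. Lemma 5 gives
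$$e^{nE+\Delta}P_{e,m}+e^{nR+\Delta}\beta_m(\boldsymbol\alpha(m))\ge\tfrac12 .\tag{12}$$

*Counting.* Over a fixed sequence of replacers, nothing passes from the sender to the receiver. His state is thus independent of the message, and $\sum_m\beta_m(\boldsymbol\alpha)=1$ for each $\boldsymbol\alpha$.

The order $\alpha_{l+1}$ depends only on $X_l-Y_l$. This difference is determined by $l$ and by the integers $a'-b'\in\{-J,\dots,J\}$ of the earlier subblocks. So $\boldsymbol\alpha(m)$ takes at most $(2J+1)^\ell$ values as $m$ varies, and
$$\sum\nolimits_m\beta_m(\boldsymbol\alpha(m))\le(2J+1)^\ell .$$
Average (12) over $m$. By the hypothesis on $M$, the second term contributes at most $\frac14$. ∎

The same argument applies with a fixed channel $\mathcal M$ in place of the replacers, and then no counting is needed. Suppose that $-\ln\kappa_\alpha(\mathcal N\|\mathcal M)\le\alpha E+\theta R$ for all $\alpha$. Then the two error probabilities of any adaptive $n$-use test satisfy $e^{nE}\varepsilon_1+e^{nR}\varepsilon_2\ge e^{-o(n)}$. This gives converses of Hoeffding and Chernoff type for the discrimination of arbitrary quantum channels.

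### C. Proofs of the Main Results

*Proof of Theorem 1.* Take $k=\lceil n^{1/3}\rceil$ and $\ell=\lceil n/k\rceil$. Extend the code to length $k\ell<n+k$ by ignoring the additional uses. Then $J=O(k\ln k)$, so $\Delta$ and $\ell\ln(2J+1)$ are both $O(n^{2/3}\ln n)$. Apply Lemma 7 with $E=E_{sp}(R)$. The asymptotic claim follows by applying the bound at every $R'<R$. ∎

*Proof of Theorem 2.* Equation (2) is part of Lemma 2. That lemma also shows that $C_\alpha$ is nondecreasing, since $D_\alpha$ is. For $R\ge C_{1/2}$, orders below $\frac12$ therefore contribute no positive term to $E_{sp}(R)$, so $R_{cr}\le C_{1/2}$.

With $C_\alpha$ given by (2), it is proved in [6], [7] that
$$\underline E(R)\ge\sup_{1/2\le\alpha<1}\tfrac{1-\alpha}\alpha(C_\alpha-R).$$
The right side is continuous in $R$ and equals $E_{sp}(R)$ for $R>R_{cr}$. Theorem 1 gives the matching upper bound on $\overline E_{fb}(R)$. ∎

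*Proof of Theorem 3.* Put $\delta=C-R$. Position-based coding [23] gives, for all $\rho$ and $\alpha$, entanglement-assisted codes with
$$P_e\le4M^\theta\,Q_\alpha(\omega^\rho\|\omega^\rho_{\mathsf R}\otimes\omega^\rho_{\mathsf B})^n .$$
Take a $\rho$ attaining $\nu$. By (6), $\underline E_{ea}(R)\ge\theta\delta-\theta^2\nu/2-O(\theta^3)$. Choosing $\theta=\delta/\nu'$ with any $\nu'>\nu$ gives
$$\liminf_{\delta\downarrow0}\underline E_{ea}(R)/\delta^2\ge1/(2\nu').$$
This proves the lower bound, and settles the case $\nu=0$.

Now let $0<\nu'<\nu$. By Lemmas 3 and 4, there is a $\theta_0>0$ such that
$$C_\alpha\le C-\tfrac{\nu'}2\min(\theta,\theta_0)\qquad\forall\alpha\in(0,1).$$
If $2\delta/\nu'<\theta_0$, then only $\theta<2\delta/\nu'$ can contribute a positive term to $E_{sp}(R)$. Hence
$$E_{sp}(R)\le\frac{\max_\theta\,\theta(\delta-\theta\nu'/2)}{1-2\delta/\nu'}=\frac{\delta^2}{2\nu'(1-2\delta/\nu')} .$$
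The right side is continuous in $\delta$, so by Theorem 1 it also bounds $\overline E_{fb}(R)$. Divide by $\delta^2$, let $\delta\downarrow0$, and then let $\nu'\uparrow\nu$. ∎

## References

[1] B. Nakiboğlu, "The Augustin center and the sphere packing bound for memoryless channels," *Proc. IEEE ISIT*, 2017.

[2] U. Augustin, *Noisy Channels*, Habilitation thesis, Universität Erlangen-Nürnberg, 1978.

[3] B. Nakiboğlu, "The sphere packing bound via Augustin's method," *IEEE Trans. Inf. Theory*, vol. 65, 2019.

[4] B. Nakiboğlu, "The sphere packing bound for DSPCs with feedback à la Augustin," *IEEE Trans. Commun.*, vol. 67, 2019.

[5] M. Dalai, "Lower bounds on the probability of error for classical and classical-quantum channels," *IEEE Trans. Inf. Theory*, vol. 59, 2013.

[6] J. M. Renes, "Tight lower bound on the error exponent of classical-quantum channels," *IEEE Trans. Inf. Theory*, vol. 71, 2025.

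[7] K. Li and D. Yang, "Reliability function of classical-quantum channels," *Phys. Rev. Lett.*, vol. 134, 2025.

[8] A. Oufkir, M. Tomamichel, and M. Berta, "Error exponent of activated non-signaling assisted classical-quantum channel coding," preprint, 2024.

[9] G. Bowen, "Quantum feedback channels," *IEEE Trans. Inf. Theory*, vol. 50, 2004.

[10] T. Cooney, M. Mosonyi, and M. M. Wilde, "Strong converse exponents for a quantum channel discrimination problem and quantum-feedback-assisted communication," *Commun. Math. Phys.*, vol. 344, 2016.

[11] M. M. Wilde, "Finite-blocklength classical communication over the quantum erasure channel with and without classical feedback," arXiv:2610.00440, 2026.

[12] F. Salek, M. Hayashi, and A. Winter, "Usefulness of adaptive strategies in asymptotic quantum channel discrimination," *Phys. Rev. A*, vol. 105, 2022.

[13] N. Datta, M. Tomamichel, and M. M. Wilde, "On the second-order asymptotics for entanglement-assisted communication," *Quantum Inf. Process.*, vol. 15, 2016.

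[14] M. Nussbaum and A. Szkoła, "The Chernoff lower bound for symmetric quantum hypothesis testing," *Ann. Statist.*, vol. 37, 2009.

[15] D. Blackwell, "An analog of the minimax theorem for vector payoffs," *Pacific J. Math.*, vol. 6, 1956.

[16] Y. Freund and R. E. Schapire, "A decision-theoretic generalization of on-line learning and an application to boosting," *J. Comput. Syst. Sci.*, vol. 55, 1997.

[17] D. Petz, "Quasi-entropies for finite quantum systems," *Rep. Math. Phys.*, vol. 23, 1986.

[18] M. M. Wilde, M. Berta, C. Hirche, and E. Kaur, "Amortized channel divergence for asymptotic quantum channel discrimination," *Lett. Math. Phys.*, vol. 110, 2020.

[19] H. Kosaki, "Interpolation theory and the Wigner–Yanase–Dyson–Lieb concavity," *Commun. Math. Phys.*, vol. 87, 1982.

[20] R. Duan, Y. Feng, and M. Ying, "Perfect distinguishability of quantum operations," *Phys. Rev. Lett.*, vol. 103, 2009.

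[21] J. Bergh and J. Löfström, *Interpolation Spaces: An Introduction*, Springer, 1976.

[22] M. Christandl, R. König, and R. Renner, "Postselection technique for quantum channels with applications to quantum cryptography," *Phys. Rev. Lett.*, vol. 102, 2009.

[23] H. Qi, Q. Wang, and M. M. Wilde, "Applications of position-based coding to classical communication over quantum channels," *J. Phys. A*, vol. 51, 2018.
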